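\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\wD}{\widetilde{D}}
\newcommand{\wR}{\widetilde{R}}
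\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}

\title[Sigma-invariants of hyperbolic manifolds]%
{Sigma-invariants of arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bieri--Neumann--Strebel invariant $\Sigma^1$ of a compact $3$-manifold
is a symmetric union of cones on faces of the Thurston ball, while that of a
compact K\"ahler manifold is the complement of a subspace arrangement. We show
that no such pattern holds for real hyperbolic manifolds of higher dimension.
If $M$ is a closed arithmetic hyperbolic manifold of simplest type and
$\dim M\ge 4$, then every finite union of open rational polyhedra is an affine
slice of $\Sigma^1(M')$, for some finite cover $M'$ of $M$. The slices are
computed exactly from the initial forms of prescribed Laurent polynomials.
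As applications, we realize tropical varieties as loci along which Suciu's
upper bound is attained, and we show that $\pi_1(M)$ is virtually a strictly
ascending HNN extension of a finitely generated group.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

\subsection{The BNS invariant}

To a finitely generated group $G$, Bieri, Neumann, and Strebel \cite{BNS}
attached an open cone $\Sigma^1(G)\subset H^1(G,\R)$, which tells which normal
subgroups with abelian quotient are finitely generated. For a compact manifold
$M$, we write $\Sigma^1(M)=\Sigma^1(\pi_1(M))$.

The shape of this cone is understood for two large classes of manifolds.
If $M$ is a $3$-manifold, then $\Sigma^1(M)$ is the union of the open cones on
the fibered faces of the Thurston norm ball \cite{Th, BNS}; in particular, it
is symmetric and its components are convex. If $M$ is a K\"ahler manifold, for
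instance a complex hyperbolic one, then $\Sigma^1(M)$ is the complement of
finitely many rational linear subspaces. This is a theorem of Delzant
\cite{De10}, recently extended to smooth quasi-projective varieties by Liu
\cite{Liu}.

In \cite{Su21}, Suciu gave a common framework for these computations. Building
on \cite{BGr, PS10}, he proved that $\Sigma^1(G)$ always avoids the
tropicalization of the characteristic variety $\VV^1(G)$. Integral and twisted
refinements of this bound appear in \cite{LL, LS}. For any geometric class of
manifolds, one may then ask which cones occur, and which tropical varieties
occur as their complements.

\subsection{Real hyperbolic manifolds}

We study these questions for closed, real hyperbolic manifolds of dimension
$n\ge 4$, which are natural relatives of both classes above. We work with
arithmetic manifolds \emph{of simplest type}, that is, those defined by
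quadratic forms (see \S\ref{subsec:lattices}). They form infinitely many
commensurability classes in each dimension, and they include all the arithmetic
manifolds of even dimension.

What is known here mostly concerns the existence of points in $\Sigma^1$. By
Kielak's theorem \cite{Ki20}, together with \cite{Ag08, BHW}, each of these
manifolds has a finite cover whose group maps onto $\Z$ with finitely generated
kernel. Explicit examples of such maps, built from right-angled polytopes, are
given in \cite{JNW, BM, IMM}. For one cusped $4$-manifold, Battista and Martelli
\cite{BM} determined all the classes represented by perfect circle-valued Morse
functions, and found the cones on the facets of a polytope, as in dimension~$3$.

Our main result (proved in \S\ref{subsec:polyhedral}) shows that the general
picture is entirely different. By an \emph{open rational polyhedron} we mean a
subset of $\R^k$ defined by finitely many strict affine inequalities with
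rational coefficients.

\begin{theorem}
\label{thm:intro-poly}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type, with
$\dim M\ge 4$. Let $U_+$ and $U_-$ be finite unions of open rational polyhedra
in $\R^k$. Then there are a finite cover $M'\to M$ and linearly independent
classes $\alpha_0,\dots,\alpha_k\in H^1(M',\Z)$ such that, for all $x\in \R^k$,
\[
\pm(\alpha_0+x_1\alpha_1+\cdots+x_k\alpha_k)\in \Sigma^1(M')
\iff x\in U_{\pm}.
\]
\end{theorem}

Thus, every rational polyhedral BNS invariant can be found inside the BNS
invariant of a finite cover of one given manifold. Both of the features
inherited from the Thurston norm fail, as follows.

\begin{corollary}
\label{cor:intro-hnn}
Let $M$ be as in Theorem \ref{thm:intro-poly}.
\begin{enumerate}
\item \label{c1}
There is a finite cover $M'$ with $\Sigma^1(M')\ne -\Sigma^1(M')$, whose
fundamental group is a strictly ascending HNN extension of a finitely
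generated group.
\item \label{c2}
There is a finite cover $M'$ such that $\Sigma^1(M')$ has a non-convex
component, and is not the complement of a subspace arrangement.
\end{enumerate}
\end{corollary}

Theorem \ref{thm:intro-poly} prescribes a slice of $\Sigma^1(M')$, not the
whole set. We have no control over $b_1(M')$, and we make no claim about
the classes outside the span of the $\alpha_i$.

\subsection{Tropical varieties}

Theorem \ref{thm:intro-poly} is a consequence of a more precise statement,
which we prove in \S\ref{sect:main}. For a nonzero Laurent polynomial
$f=\sum c_w t^w$ in $m$ variables and a vector $\xi\in\R^m$, let $\init_\xi f$
be the sum of the terms of $f$ for which $\xi\cdot w$ is least. A homomorphism
$\Phi\colon G\to\Z^m$ turns each $\xi\in \R^m$ into an additive character
$\xi\cdot\Phi$, and each $z\in(\C^\times)^m$ into a multiplicative character
$z^{\Phi}$.

\begin{theorem}
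\label{thm:main}
Let $M$ be as in Theorem \ref{thm:intro-poly}, and let $f_1,\dots,f_s$ be
nonzero elements of $\Z[t_1^{\pm1},\dots,t_m^{\pm1}]$, where $m,s\ge 1$. Then
there are a finite cover $M'\to M$ and a homomorphism
$\Phi\colon \pi_1(M')\to\Z^m$ with finite cokernel such that the following hold.
\begin{enumerate}
\item \label{m1}
The class $\xi\cdot\Phi$ belongs to $\Sigma^1(M')$ if and only if $\xi_1\ne 0$
and $\init_\xi f_i=\pm t^w$ for some $i$ and some $w\in \Z^m$.
\item \label{m2}
The character $z^\Phi$ belongs to $\VV^1(M')$ if $z_1=1$, and also if
$z_1$ is not a root of unity and $f_1(z)=\cdots=f_s(z)=0$.
\end{enumerate}
\end{theorem}

For example, take a single polynomial $f$ whose coefficients at the vertices of
its Newton polytope are $\pm1$. The complement of $\Sigma^1(M')$ then meets
$\R^m$ in the union of the tropical hypersurface of $f$ and the hyperplane
$\xi_1=0$, and Suciu's bound is attained on all of $\R^m$; see
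Corollary \ref{cor:sharp}.

\subsection{The method}

We cut $\HH^n$ along two widely spaced families of hyperplanes. An arithmetic
argument shows that each complementary region contains a connected network of
further hyperplanes. Using Dehn filling and Kielak's theorem, we then find a
character which lies in $\Sigma^1$ of the stabilizer of every region, and which
vanishes on the stabilizers of exactly a prescribed set of facets. Membership
in $\Sigma^1$ of the whole lattice becomes a connectivity problem on the dual
graph. Finally, we arrange the prescribed facets so that this problem reads
off the initial forms of the $f_i$.

Several ideas come from earlier work. The use of congruences to separate
hyperplanes goes back to Millson \cite{Mi76}, and was developed by Bergeron,
Haglund, and Wise \cite{BHW}. Deducing membership in $\Sigma^1$ from the
stabilizers of an action is a method of Meier, Meinert, and VanWyk \cite{MMV}.
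The condition on initial forms in Theorem \ref{thm:main} is the one that governs
metabelian groups \cite{BS80}, and it parallels Brown's rule for one-relator
groups \cite{Br}.

\subsection{Organization}

In \S\ref{sect:bns} we recall the BNS invariant and prove a connectivity
criterion. In \S\ref{sect:sparse} we study sparse systems of hyperplanes, and
in \S\ref{sect:arith} we construct such systems for arithmetic lattices.
The regions are fibered in \S\ref{sect:fiber}, while in \S\ref{sect:branched}
we build a branched hypersurface from a list of Laurent polynomials. We prove
Theorem \ref{thm:main} in \S\ref{sect:main}, and conclude in
\S\ref{sect:apps} with applications and examples.

\section{BNS invariants and actions on graphs}
\label{sect:bns}

We begin by fixing conventions; for details we refer to \cite{BNS, Br, St}.

\subsection{The invariant}
\label{subsec:sigma}

Let $G$ be a group with a finite, symmetric generating set. The edges of its
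Cayley graph join $g$ to $gs$, for each generator $s$. A nonzero homomorphism
$\chi\colon G\to\R$ belongs to $\Sigma^1(G)$ if the set $\{\chi\ge0\}$ spans a
connected subgraph. In this case $\{\chi\ge c\}$ is connected for every
$c\in \R$. Indeed, this set contains a translate of $\{\chi\ge 0\}$, which is
reached from any point by repeating a generator of positive value.

The set $\Sigma^1(G)$ is an open cone, independent of the generators. We will
use the following standard facts.
\begin{enumerate}
\item[(S1)] A character which factors through an epimorphism onto a non-abelian
free group does not belong to $\Sigma^1(G)$.
\item[(S2)] An epimorphism $\chi\colon G\to\Z$ has finitely generated kernel if
and only if $\pm\chi\in\Sigma^1(G)$. If exactly one of $\chi$ and $-\chi$
belongs to $\Sigma^1(G)$, then $G$ is a strictly ascending HNN extension of a
finitely generated group.
\item[(S3)] Let $\widehat{\Q G}_\chi$ be the Novikov ring, consisting of the
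formal sums whose support meets each set $\{\chi\le c\}$ in a finite set. If
$\chi\ne0$ and $H_1(G,\widehat{\Q G}_{\pm\chi})=0$, then
$\pm\chi\in\Sigma^1(G)$. This is Sikorav's theorem; for rational coefficients,
see \cite[\S3]{Ki20}.
\end{enumerate}

\subsection{The tropical bound}

The first characteristic variety of $G$ is the Zariski closed set
\[
\VV^1(G)=\{\rho\in\Hom(G,\C^\times)\mid H^1(G,\C_\rho)\ne0\}.
\]
For a subvariety $W\subset \Hom(G,\C^\times)$, the set
$\Trop(W)\subset H^1(G,\R)$ is the closure of the set of characters
$\val\circ\rho$, where $\rho$ runs through the points of $W$ over the field of
Puiseux series. For a hypersurface $V(f)\subset(\C^\times)^m$, it consists of
those $\xi$ for which $\init_\xi f$ has more than one term, see
\cite[Ch.~3]{MS}. Sign conventions vary in the literature; with the ones chosen
here, Suciu's bound takes the following form.

\begin{theorem}[\cite{Su21}]
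\label{thm:suciu}
For every finitely generated group $G$, the sets $\Sigma^1(G)$ and
$\Trop(\VV^1(G))$ are disjoint.
\end{theorem}

\subsection{A connectivity criterion}
\label{subsec:criterion}

Suppose the finitely generated group $G$ acts on a connected graph $\GG$, with
finitely many orbits of vertices and edges, and with finitely generated vertex
stabilizers $G_v$. Fix a character $\chi\colon G\to\R$. We say that an edge is
\emph{dead} if $\chi$ vanishes on its stabilizer, and \emph{living} otherwise.
A \emph{height function} is a real-valued function $h$ on the set of dead edges
such that $h(ge)=\chi(g)+h(e)$. Let $\GG_h$ be the graph obtained from $\GG$ by
deleting the dead edges of negative height, while keeping all the vertices.

\begin{lemma}
\label{lem:criterion}
Suppose that $\chi|_{G_v}\in\Sigma^1(G_v)$ for every vertex $v$, and let $h$ be
a height function. Then $\chi\in\Sigma^1(G)$ if and only if $\GG_h$ is
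connected.
\end{lemma}

\begin{proof}
Observe that if $\gamma$ is a finite path in $\GG$, then $g\gamma\subset\GG_h$
whenever $\chi(g)$ is large.

Suppose $\chi\in\Sigma^1(G)$. Fix a vertex $v_0$ and, for each generator $s$,
a path from $v_0$ to $sv_0$. If $c$ is large, the translates of these paths by
elements of $\{\chi\ge c\}$ lie in $\GG_h$. Since $\{\chi\ge c\}$ is connected,
the vertices $gv_0$ with $\chi(g)\ge c$ all lie in one component of $\GG_h$.
Now let $v$ be any vertex, and let $\gamma$ be a path from $v$ to $v_0$. As
$\chi|_{G_v}\ne 0$, we may pick $g\in G_v$ with $\chi(g)$ as large as we
please. Then $g\gamma$ joins $v$ to $gv_0$ in $\GG_h$, and so $\GG_h$ is
connected.

Conversely, suppose $\GG_h$ is connected. Choose a representative in each orbit
of vertices. For a vertex $u$ with representative $v$, put
$G[u]=\{g\in G\mid gv=u\}$. This is a left coset of $G_v$, and $gG[u]=G[gu]$.
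In each orbit of edges, choose an edge $e$, with endpoints $u$ and $u'$, and
elements $a_e\in G[u]$ and $a'_e\in G[u']$. Enlarge the generating set of $G$ so
that it contains the elements $a_e^{-1}a'_e$, as well as generators for the
stabilizers of the representative vertices. By hypothesis, each set
$G[u]\cap\{\chi\ge c\}$ is then nonempty and connected.

Every edge of $\GG_h$ has the form $ge$, where $e$ is one of the chosen edges.
We may arrange that $\chi(g)$ is bounded below, independently of the edge.
Indeed, if $e$ is dead then $\chi(g)\ge -h(e)$, and if $e$ is living we may
multiply $g$ by a suitable element of $G_e$. Hence there is a number
$c\in\chi(G)$ such that the adjacent elements $ga_e$ and $ga'_e$ always lie in
$\{\chi\ge c\}$. Since $\GG_h$ is connected, the union of the sets
$G[u]\cap\{\chi\ge c\}$ is connected. This union is $\{\chi\ge c\}$, which is a
translate of $\{\chi\ge0\}$.
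\end{proof}

\section{Sparse systems of hyperplanes}
\label{sect:sparse}

This section contains the elementary hyperbolic geometry that we need.
From now on, $n\ge 4$.

\subsection{Walls, ridges, and facets}
\label{subsec:walls}

\begin{definition}
An \emph{$\ell$-sparse system} in $\HH^n$ is a collection of cooriented
hyperplanes, called \emph{walls}, each colored red or blue, such that any two
distinct walls either are at distance greater than $\ell$, or have different
colors and meet at a right angle.
\end{definition}

Let $Z$ be the union of the walls. The components of $\HH^n\setminus Z$ are the
\emph{regions}, and the nonempty intersections of two walls are the
\emph{ridges}. Distinct ridges are more than $\ell$ apart. The ridges cut each
wall into closed convex sets, called \emph{facets}.

The \emph{dual graph} $\GG$ has a vertex for each region and an edge for each
facet; the edges are oriented by the coorientations of the walls. Each ridge
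lies on four facets, which form a $4$-cycle in $\GG$. Since $\HH^n$ is simply
connected, these cycles generate $H_1(\GG,\Z)$. Consequently, a $1$-cochain on
$\GG$ which sums to zero around every ridge is a coboundary.

\begin{lemma}
\label{lem:local}
Let $E\ne E'$ be facets, and let $p\in E$ and $p'\in E'$ be points with
$\dist(p,p')\le\ell$. Then $E$ and $E'$ share a ridge, and this ridge contains
a point $x$ which is within $\dist(p,p')$ of both $p$ and $p'$.
\end{lemma}

\begin{proof}
If $E$ and $E'$ lie in the same wall, then the segment $[p,p']$ meets a ridge
at some point $x$. Otherwise, their walls are orthogonal, and we let $x$ be the
projection of $p$ to their intersection; the triangle $pxp'$ then has a right
angle at $x$, or is degenerate. In both cases the segments $[p,x]$ and $[p',x]$
have length at most $\dist(p,p')\le \ell$, and so they meet no other ridge.
Hence, they lie in $E$ and $E'$, respectively.
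\end{proof}

\begin{lemma}
\label{lem:core}
Let $\Omega$ be a region, and suppose $0<2\tau<\ell$. Then the set
$\Omega_\tau=\{x\in\Omega\mid \dist(x,Z)\ge\tau\}$ is nonempty and
path-connected.
\end{lemma}

\begin{proof}
If $x\in\Omega$ is within $\tau$ of a (necessarily unique) red wall $H$, push
it perpendicularly away from $H$ until it is at distance $\tau$. The other red
walls remain more than $\tau$ away. A blue wall that comes within $\tau$ of the
moving point is orthogonal to $H$, and so the distance to it does not decrease.
This defines a continuous map $\Omega\to\Omega$. Composing it with the
analogous map for the blue walls gives a retraction $\Omega\to\Omega_\tau$.
\end{proof}

\subsection{Quasiconvexity}

\begin{lemma}
\label{lem:tree}
There are constants $\ell_0$ and $\kappa$, depending only on $n$, such that the
following hold for every $\ell$-sparse system with $\ell\ge\ell_0$.
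\begin{enumerate}
\item \label{t1}
The intersection graph of the walls is a forest, and so is the incidence graph
of facets and ridges.
\item \label{t2}
If $D$ is a connected union of facets, then every geodesic joining two points
of $D$, or two of its ideal points, stays within $\kappa$ of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each component of $Z$ its path metric. Near a ridge, $Z$ consists of four
half-spaces glued along their boundary. Thus $Z$ is locally
$\operatorname{CAT}(-1)$, and every union of facets is locally convex in $Z$,
see \cite[Ch.~II.11]{BH}.

Let $\gamma$ be a local geodesic of $Z$. A subpath of length at most $\ell$
meets at most one wall of each color. The union of these walls is
$\operatorname{CAT}(-1)$, so the subpath is a geodesic in it. By
Lemma~\ref{lem:local}, its length is at most twice the hyperbolic distance
between its endpoints. By the local-to-global principle for quasigeodesics
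\cite[Ch.~3]{CDP}, once $\ell$ is large enough, $\gamma$ is a quasigeodesic of
$\HH^n$, with constants independent of $\ell$ and of the system.

In particular, a local geodesic whose endpoints coincide has uniformly bounded
length. If $\ell$ exceeds this bound, the previous paragraph shows that the
length is zero. Every based loop in $Z$ is homotopic to a local geodesic, so the
components of $Z$ are simply connected. A cycle in either of the graphs in
\eqref{t1} would give an essential loop in $Z$, and this proves \eqref{t1}.

The components of $Z$ are therefore $\operatorname{CAT}(-1)$. A connected union
of facets is locally convex, hence convex, in its component. Claim \eqref{t2}
now follows from the stability of quasigeodesics.
\end{proof}

\section{Arithmetic lattices}
\label{sect:arith}

We now construct a sparse system whose regions contain many hyperplanes with
cocompact stabilizers.

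\subsection{Lattices of simplest type}
\label{subsec:lattices}

Let $\Bbbk\subset\R$ be a totally real number field, different from $\Q$, with
ring of integers $\OO$. Let $\langle\ ,\ \rangle$ be an $\OO$-valued symmetric
bilinear form on $L=\OO^{n+1}$ which has signature $(n,1)$, and whose other
Galois conjugates are positive definite. The quadratic form
$q(v)=\langle v,v\rangle$ is anisotropic over $\Bbbk$. We take for $\HH^n$ one
sheet of $\{q=-1\}\subset\R^{n+1}$. The isometries of $L$ preserving this sheet
form a cocompact lattice.

A closed hyperbolic $n$-manifold, $n\ge 4$, is arithmetic of simplest type if it
is commensurable with the quotient by such a lattice. Since our results allow
passing to finite covers, we may assume that $M=\HH^n/\Gamma$, where $\Gamma$
is a torsion-free subgroup of finite index in this lattice. By \cite{BHW}, the
group $\Gamma$ is virtually compact special, and its quasiconvex subgroups are
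separable. We write $\Gamma(N)$ for the kernel of the action of $\Gamma$ on
$L/NL$.

Let $L^*\supset L$ be the dual lattice, so that $L^{**}=L$. A vector $v$ with
$q(v)>0$ defines a hyperplane $H_v=v^{\perp}\cap\HH^n$, cooriented by the sign
of $\langle\,\cdot\,,v\rangle$.

\begin{lemma}
\label{lem:finite}
Fix positive numbers $a$, $b$, and $\tau$.
\begin{enumerate}
\item \label{f1}
The hyperplanes $H_u$ with $u\in L^*$ and $q(u)=a$ form a locally finite family.
\item \label{f2}
Only finitely many values $\langle u,v\rangle$ arise from vectors $u\in L^*$
and $v\in L$ with $q(u)=a$, $q(v)=b$, and $\dist(H_u,H_v)\le\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors in \eqref{f1} whose hyperplanes meet a given compact set are bounded
in $\R^{n+1}$. Their other Galois conjugates are bounded too, by definiteness;
hence there are finitely many of them. In \eqref{f2}, the algebraic integer
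$\langle u,v\rangle$ has absolute value at most $\sqrt{ab}\,\cosh\tau$, and its
other conjugates are bounded by the Cauchy--Schwarz inequality.
\end{proof}

We will repeatedly use the following standard fact. If a cocompact lattice
permutes a locally finite, indexed family of nonempty closed sets, then there
are finitely many orbits, and the stabilizer of each member acts cocompactly
on it.

\subsection{Congruence walls}

Fix orthogonal vectors $v_1,v_2\in L$ with $q(v_i)>0$. For an integer $N>0$, put
\begin{equation}
\label{eq:walls}
\WW_i=\{w\in L\mid q(w)=q(v_i) \text{ and } w\equiv v_i \bmod NL\}.
\end{equation}
The hyperplanes $H_w$ with $w\in\WW_1$ will be the red walls, and those with
$w\in\WW_2$ will be the blue walls. The group $\Gamma(N)$ permutes them,
preserving colors and coorientations.

\begin{lemma}
\label{lem:sparse}
Given $\ell$, the walls form an $\ell$-sparse system for all large $N$.
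\end{lemma}

\begin{proof}
Let $w\in\WW_i$ and $w'\in\WW_j$ satisfy $\dist(H_w,H_{w'})\le\ell$. By
Lemma~\ref{lem:finite}, the number $\langle w,w'\rangle-\langle v_i,v_j\rangle$
lies in a finite set which does not depend on $N$. It also lies in $N\OO$, and
so it vanishes when $N$ is large. If $i\ne j$, the two walls are orthogonal.
If $i=j$, then $q(w-w')=0$, and so $w=w'$.
\end{proof}

\subsection{Hyperplanes that avoid the walls}
\label{subsec:free}

Call a finite subset $\BB\subset L^*$ \emph{redundant} if, whenever it is
split into two parts, one of the parts generates the $\OO$-module $L^*$.

\begin{lemma}
\label{lem:redundant}
Every nonempty open cone in $\R^{n+1}$ contains a redundant set.
\end{lemma}

\begin{proof}
We may assume the cone is convex. It contains a vector $u\in L^*$. If
$b_1,b_2,\dots$ is a finite set of generators for $L^*$ and $a$ is a large
integer, then the vectors $e_0=au$ and $e_i=au+b_i$ lie in the cone and generate
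$L^*$. Let $\BB$ consist of all the $e_i$ and all the sums $e_i+e_j$. Suppose
$\BB\subset L_1\cup L_2$, with $L_1$ and $L_2$ proper submodules. Pick
$e_i\notin L_1$ and $e_j\notin L_2$. Then $e_i\in L_2$ and $e_j\in L_1$, so
$e_i+e_j$ lies in neither submodule, a contradiction.
\end{proof}

Fix a point $o\in\HH^n$ and a number $\delta>0$ such that every point of $\HH^n$
is within $\delta$ of the orbit $\Gamma o$. Let $T$ be the finite set of all
$t\in\Gamma$ with $\dist(o,to)\le3\delta$. Take any hyperplane $H$ and, for each
$t\in T$, a hyperplane that crosses both $H$ and $tH$ transversely. Crossing is
an open condition. Hence, by Lemma~\ref{lem:redundant}, there are redundant sets
$\BB_*$ and $\BB_t$ ($t\in T$), on which $q$ is positive, such that
\begin{equation}
\label{eq:cross}
H_u \text{ crosses } H_{u'} \quad\text{for all $u\in\BB_t$ and
$u'\in\BB_*\cup t\BB_*$.}
\end{equation}

We call the hyperplanes $H_{gu}$, with $g\in\Gamma$ and $u$ in one of these
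sets, \emph{auxiliary}. They form a locally finite family which does not depend
on $N$. An auxiliary hyperplane is \emph{free} if its distance to every wall
is greater than the constant $\kappa$ of Lemma~\ref{lem:tree}.

An auxiliary hyperplane passing near a given point may well meet a wall
somewhere far away. The next lemma shows that this cannot happen to all the
members of a redundant set at once.

\begin{lemma}
\label{lem:avoid}
There is a constant $\lambda>0$ such that the following holds for all large $N$.
Let $\BB$ be one of the sets $\BB_*$, $\BB_t$, and let $g\in\Gamma$ satisfy
$\dist(go,Z)\ge\lambda$. Then, for some $u\in\BB$, the hyperplane $H_{gu}$ is
free and lies in the same region as $go$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:finite}, there is a finite set $S\subset\OO$, independent of
$N$, which contains $\langle gu,w\rangle$ whenever an auxiliary hyperplane
$H_{gu}$ is within $\kappa$ of a wall $H_w$.

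Consider the finitely many functions $\sigma\colon\BB'\to S$, where $\BB'$ is
a subset of one of our redundant sets and generates $L^*$. If $\sigma$ extends
to an $\OO$-linear form on $L^*$, write this form as
$\langle\,\cdot\,,y_\sigma\rangle$, with $y_\sigma\in L$. If not, choose a
relation $\sum c_uu=0$ over $\OO$ for which $\sum c_u\sigma(u)\ne0$. Take $N$ so
large that $N\OO$ contains none of these nonzero sums, and none of the nonzero
numbers of the form $q(y_\sigma)-q(v_i)$. Take $\lambda$ greater than the
distance from $o$ to each $H_u$ with $u$ in one of the redundant sets, and to
each $H_{y_\sigma}$ with $q(y_\sigma)>0$.

Suppose that no hyperplane $H_{gu}$ with $u\in\BB$ is free. For each $u\in \BB$,
choose a wall $H_{w_u}$ within $\kappa$ of $H_{gu}$. Since $\BB$ is redundant,
there is an index $i$ such that $\BB'=\{u\in\BB\mid w_u\in\WW_i\}$ generates
$L^*$. Define $\sigma\colon \BB'\to S$ by $\sigma(u)=\langle gu,w_u\rangle$.
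As $w_u\equiv v_i \bmod NL$, we have
\[
\sigma(u)\equiv\langle u,g^{-1}v_i\rangle \bmod N\OO .
\]
The right-hand side is linear in $u$. By the choice of $N$, the function
$\sigma$ must extend to a linear form. The vector $y_\sigma-g^{-1}v_i$ pairs
with $L^*$ into $N\OO$, and so it lies in $NL$. Thus
$q(y_\sigma)\equiv q(v_i) \bmod N\OO$, which forces $q(y_\sigma)=q(v_i)$. We
conclude that $gy_\sigma\in\WW_i$. But the wall $H_{gy_\sigma}$ is at distance
less than $\lambda$ from $go$, a contradiction.

Hence some $H_{gu}$ is free. It meets the open ball of radius $\lambda$ about
$go$, and so it lies in the region containing $go$.
\end{proof}

For the rest of the paper, we fix a number
\begin{equation}
\label{eq:ell}
\ell>\max\{\ell_0,\,2\kappa,\,2(\lambda+\delta)\},
\end{equation}
and then an integer $N$ for which Lemmas \ref{lem:sparse} and \ref{lem:avoid}
hold. This fixes the walls.

\begin{proposition}
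\label{prop:network}
Let $\Omega$ be a region. Consider the graph whose vertices are the free
hyperplanes in $\Omega$, with two of them adjacent when they cross. This graph
has a connected component $\NN_\Omega$ which is invariant under the stabilizer
of $\Omega$ in $\Gamma(N)$.
\end{proposition}

\begin{proof}
For $x\in\Omega_{\lambda+\delta}$, let $\NN(x)$ be the set of free hyperplanes
$H_{gu}\subset \Omega$ with $u\in\BB_*$ and $\dist(go,x)\le\delta$. By
Lemma~\ref{lem:avoid}, this set is nonempty.

Let $x,x'\in\Omega_{\lambda+\delta}$ be at most $\delta$ apart, and let
$H_{gu}\in\NN(x)$ and $H_{g'u'}\in\NN(x')$. Then $g'=gt$ for some $t\in T$.
Lemma~\ref{lem:avoid} provides a free hyperplane $H_{gu''}\subset\Omega$ with
$u''\in\BB_t$. By \eqref{eq:cross}, it crosses both $H_{gu}$ and $H_{g'u'}$.
By Lemma~\ref{lem:core}, the set $\Omega_{\lambda+\delta}$ is nonempty and
connected. Therefore, the union of all the sets $\NN(x)$ lies in a single
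component of the graph. This union is invariant, and hence so is the component.
\end{proof}

\section{Fibering the regions}
\label{sect:fiber}

Our next goal is a character that fibers the stabilizer of every region, and
vanishes on the stabilizers of a prescribed set of facets.

\subsection{Dehn filling and virtual fibering}

We rely on two deep results. The first combines theorems of Wise and of Agol,
Groves, and Manning.

\begin{theorem}[\cite{Wi21, AGM09}]
\label{thm:filling}
Let $G$ be a torsion-free, hyperbolic, virtually compact special group, and let
$\{B_i\}$ be a finite malnormal collection of quasiconvex subgroups. Let
$\{P_j\}$ be finitely many quasiconvex subgroups, each meeting all conjugates
of the $B_i$ trivially. Then $G$ has a virtually compact special quotient in
which each $B_i$ has finite image and each $P_j$ embeds.
\end{theorem}

Indeed, the Malnormal Special Quotient Theorem (\cite[Thm.~12.2]{Wi21}; see also
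\cite{AGM16}) provides finite-index subgroups $\dot B_i\le B_i$ such that the
Dehn filling of $G$ along any finite-index subgroups $B_i'\triangleleft B_i$
contained in $\dot B_i$ is virtually compact special. Since the $B_i$ are
residually finite, we may choose this filling to be arbitrarily long. By
\cite[Prop.~4.4]{AGM09}, the induced filling of $P_j$ embeds in every
sufficiently long filling of $G$. Under our hypothesis, the induced filling is
$P_j$ itself.

Virtually compact special groups are virtually RFRS, by \cite{Ag08}. This is
the setting of the second result.

\begin{theorem}[{\cite[Thm.~5.2]{Ki20}}]
\label{thm:kielak}
Let $G$ be a finitely generated RFRS group, and let $C_*$ be a finite complex
of finitely generated free $\Q G$-modules whose $\ell^2$-Betti numbers vanish in
degrees at most $1$. Then there are a finite-index subgroup $G'\le G$ and a
nonempty open set $U\subset H^1(G',\R)$, invariant under nonzero scalars, such
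that $H_i(\widehat{\Q G'}_\phi\otimes_{\Q G'}C_*)=0$ for all $i\le1$ and
$\phi\in U$.
\end{theorem}

\begin{corollary}
\label{cor:simult}
Let $\bar\Gamma$ be a finitely generated, virtually RFRS group. Let $\{P_j\}$ be
finitely many subgroups, each of which is either infinite cyclic or the group
of a closed hyperbolic manifold of dimension at least $3$. Then there are a
finite-index subgroup $G'\le\bar\Gamma$ and a homomorphism $\phi\colon G'\to\Z$
such that $\pm\phi$ restrict to elements of $\Sigma^1(G'\cap gP_jg^{-1})$, for
all $j$ and all $g\in\bar\Gamma$.
\end{corollary}

\begin{proof}
Let $G$ be an RFRS subgroup of finite index. The groups $G\cap gP_jg^{-1}$ fall
into finitely many $G$-conjugacy classes. Choose representatives $\pi_1(K_i)$,
where each $K_i$ is a triangulated circle or closed hyperbolic manifold of
dimension at least $3$. The $\ell^2$-Betti numbers of $K_i$ vanish in degrees $0$
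and $1$, see \cite{Do79}, and they are preserved by induction. Thus,
Theorem~\ref{thm:kielak} applies to
\[
C_*=\bigoplus\nolimits_i \Q G\otimes_{\Q\pi_1(K_i)}C_*(\widetilde K_i,\Q).
\]
Let $G'$ and $U$ be as in that theorem, and pick an integral class $\phi\in U$.

Let $P=G'\cap gP_jg^{-1}$. By the double coset formula, the complex of
$\Q G'$-modules $C_*$ has a direct summand which is induced from a free
resolution of $\Q$ over $\Q P$. Hence $H_i(P,\widehat{\Q G'}_{\pm\phi})=0$ for
$i\le1$. Restricting supports to $P$ shows that $\widehat{\Q P}_{\pm\phi}$ is a
direct summand of the $\Q P$-module $\widehat{\Q G'}_{\pm\phi}$. Therefore
$H_i(P,\widehat{\Q P}_{\pm\phi})=0$ for $i\le1$. The case $i=0$ shows that
$\phi|_P\ne0$, and then (S3) gives the claim.
\end{proof}

\subsection{A character with prescribed dead facets}

\begin{proposition}
\label{prop:relative}
Let $\Gamma_1\le\Gamma(N)$ be a subgroup of finite index, let $\DD$ be a
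nonempty $\Gamma_1$-invariant set of facets, and let $\wD$ be their union. Then
there are a finite-index subgroup $\Gamma_2\le\Gamma_1$ and a homomorphism
$\phi\colon\Gamma_2\to\Z$ such that:
\begin{enumerate}
\item \label{r1} $\phi$ vanishes on the stabilizer of each component of $\wD$;
\item \label{r2} $\phi$ is nonzero on the stabilizer of each facet not in $\DD$;
\item \label{r3} $\pm\phi$ restrict to elements of $\Sigma^1$ of the stabilizer
of each region.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\{B_i\}$ be the stabilizers in $\Gamma_1$ of a set of orbit representatives
for the components of $\wD$. By Lemma~\ref{lem:tree}, these groups are
quasiconvex, and a nontrivial element that preserves a component has its axis
within $\kappa$ of that component. By Lemma~\ref{lem:local}, points in distinct
components are more than $\ell>2\kappa$ apart. Hence the collection $\{B_i\}$ is
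malnormal.

Let $E\notin\DD$ be a facet. We claim that its stabilizer contains an element
$\gamma_E\ne 1$ whose axis does not stay within $\kappa$ of $\wD$. By
Lemma~\ref{lem:local}, it suffices to find an axis with a point at distance
greater than $\kappa$ from all the ridges of $E$. If $E$ has no ridges, any axis
will do. Otherwise $E$ has at least two, since no discrete group acts
cocompactly on a half-space. A geodesic joining ideal points of two distinct
ridges of $E$ contains a point at distance at least $\ell/2>\kappa$ from all
ridges. Its endpoints lie in the limit set of the stabilizer of $E$, so it is a
limit of axes of elements of this group. This proves the claim.

Now let $\{P_j\}$ consist of the following subgroups of $\Gamma_1$, with one
subgroup for each $\Gamma_1$-orbit of the objects in question:
\begin{itemize}
\item the stabilizer of a free hyperplane;
\item an infinite cyclic group preserving each of two crossing free hyperplanes;
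\item the group $\langle\gamma_E\rangle$, for a facet $E\notin\DD$.
\end{itemize}
Groups of the second kind exist, since the stabilizer of the pair acts
cocompactly on a copy of $\HH^{n-2}$. Each $P_j$ is quasiconvex. No nontrivial
element of $P_j$ has its axis within $\kappa$ of $\wD$, so $P_j$ meets all
conjugates of the $B_i$ trivially.

Let $\Gamma_1\to\bar\Gamma$ be the quotient given by
Theorem~\ref{thm:filling}. Since $n-1\ge3$, Corollary~\ref{cor:simult} applies
to the images of the $P_j$. Let $\Gamma_2$ be the preimage of $G'$, and pull
$\phi$ back to $\Gamma_2$. Then $\pm\phi\in\Sigma^1(\Gamma_2\cap P)$ for every
$\Gamma_1$-conjugate $P$ of one of the $P_j$; in particular, $\phi$ is nonzero on
$\Gamma_2\cap P$. This proves \eqref{r2}. Claim \eqref{r1} holds because the
$B_i$ have finite image in $\bar\Gamma$.

Finally, let $G$ be the stabilizer in $\Gamma_2$ of a region $\Omega$. It acts
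cocompactly on the closure of $\Omega$. Hence it is finitely generated, and it
has finitely many orbits of vertices and edges on the connected graph
$\NN_\Omega$ of Proposition~\ref{prop:network}. An element of $\Gamma_2$ which
preserves a hyperplane in $\Omega$ belongs to $G$. Thus, $\pm\phi$ lie in
$\Sigma^1$ of every vertex stabilizer, and all the edges are living. Claim
\eqref{r3} follows from Lemma~\ref{lem:criterion}.
\end{proof}

\begin{remark}
The assumption $n\ge4$ is essential here. If $n=3$, the stabilizers of free
hyperplanes are surface groups, whose BNS invariants are empty.
\end{remark}

\section{Branched hypersurfaces from Laurent polynomials}
\label{sect:branched}

We now choose the set $\DD$. The idea is to let one piece of a red hypersurface
play the role of an unknown, and to let a blue hypersurface add up the terms of
a polynomial, one crossing at a time.

\subsection{Building blocks}

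Let $\wR=H_{v_1}\cap H_{v_2}$. Given a finite-index subgroup
$\Gamma_0\le\Gamma(N)$, let $V_1$, $V_2$, and $R$ be the quotients of $H_{v_1}$,
$H_{v_2}$, and $\wR$ by their stabilizers in $\Gamma_0$. These are closed
manifolds. The manifold $R$ is an embedded hypersurface in each $V_i$,
cooriented by the wall of the other color. Let $Q_i$ be the result of cutting
$V_i$ along $R$.

\begin{lemma}
\label{lem:blocks}
The subgroup $\Gamma_0$ can be chosen so that each $Q_i$ is connected, and
$\pi_1(Q_i)$ has an epimorphism onto $\Z$ which vanishes on both boundary
components.
\end{lemma}

\begin{proof}
Let $\Lambda_i$ be the stabilizer of $H_{v_i}$ in $\Gamma(N)$, and cut $H_{v_i}$
along the $\Lambda_i$-translates of $\wR$. Consider one of the two pieces
adjacent to $\wR$. It is a half-space or contains another ridge, so it does not
lie in a bounded neighborhood of $\wR$. Its stabilizer acts cocompactly on it,
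and must therefore move $\wR$ to infinitely many of its boundary ridges. Choose
three of these; they are cut out by three distinct vectors of $\WW_{3-i}$. Do
this for both pieces and for $i=1,2$. Let $N'$ be a multiple of $N$ such that
the vectors in each triple are distinct modulo $N'L$, and set
$\Gamma_0=\Gamma(N')$.

Let $\Theta_i$ be the finite graph dual to the image of $\Lambda_i\wR$ in $V_i$.
Since $\Gamma_0$ is normal, $\Lambda_i$ acts on $\Theta_i$, transitively on the
edges. By the choice of $N'$, every vertex has valence at least $3$, and so
$b_1(\Theta_i)\ge2$. Some edge lies on a cycle; hence every edge does. Removing
the edge dual to $R$ thus leaves a connected graph with $b_1\ge1$. Therefore
$Q_i$ is connected, and the collapsing map from $Q_i$ to this graph yields the
required epimorphism.
\end{proof}

Fix such a $\Gamma_0$. Write $\partial_+Q_i$ for the boundary component along
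which $Q_i$ lies on the positive side of $R$, and $\partial_-Q_i$ for the other
one. For each $d\ge1$, the lemma provides a connected $d$-fold cover of $Q_i$
bounded by $d$ copies of $\partial_+Q_i$ and $d$ copies of $\partial_-Q_i$.
Gluing such covers, always matching a copy of $\partial_+Q_i$ with a copy of
$\partial_-Q_i$, produces finite covers of $V_i$. We call the copies of $R$
along which we glue the \emph{seams}.

\subsection{The complex associated to a list of polynomials}
\label{subsec:complex}

Let $f_1,\dots,f_s$ be as in Theorem~\ref{thm:main}. We add to this list the
polynomial $2(1+t_1+\cdots+t_m)f_1$, and then the negatives of all its members.
This does not change the conditions in the theorem. Write each polynomial $f$
on the new list as
\begin{equation}
\label{eq:terms}
f=\varepsilon_1t^{w_1}+\cdots+\varepsilon_rt^{w_r},\qquad \varepsilon_j=\pm1,
\end{equation}
where a term with coefficient $c$ is repeated $|c|$ times. Here $r$,
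$\varepsilon_j$, and $w_j$ depend on $f$. Over the whole list, each sign occurs
the same number of times, say $d$. Consider the following closed manifolds.

\begin{itemize}
\item A cover $V_0=X\cup X'$ of $V_1$, obtained by gluing two copies of the
$d$-fold cover of $Q_1$ to each other along their entire boundaries. We give a
seam the sign $\pm1$ if it is a copy of $\partial_\pm Q_1$ in $X$. There are $d$
seams of each sign.
\item For each $f$, the cover $V_f$ of $V_2$ obtained by gluing $2r-1$ copies of
$Q_2$ in a cycle. Going in the positive direction, we label its seams
\[
A_{f,1},\ C_{f,1},\ A_{f,2},\ \dots,\ C_{f,r-1},\ A_{f,r}.
\]
For $1\le j<r$, we let $Y_{f,j}$ be the union of the two copies of $Q_2$ on
either side of $C_{f,j}$. It is bounded by $A_{f,j}$ and $A_{f,j+1}$.
\item For each $f$ and each $1\le j<r$, a copy $V_{f,j}$ of $V_1$, with its
single seam.
\end{itemize}

Glue the seams $A_{f,j}$ bijectively to the seams of $V_0$, so that $A_{f,j}$ is
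matched with a seam of sign $\varepsilon_j$. Glue $C_{f,j}$ to the seam of
$V_{f,j}$. All the gluings are by the identity of $R$. The result is a compact,
connected complex $K$, equipped with a map to $\HH^n/\Gamma_0$.

\begin{lemma}
\label{lem:embed}
This map lifts to an embedding of $K$ in $M_1=\HH^n/\Gamma_1$, for some
finite-index subgroup $\Gamma_1\le\Gamma_0$.
\end{lemma}

\begin{proof}
The universal cover $\widetilde K$ is a tree of copies of $\HH^{n-1}$, each of
which maps isometrically onto a wall. Distinct neighbors of a given copy are
attached along distinct ridges. Thus, the tree maps locally injectively to the
intersection graph of the walls. By Lemma~\ref{lem:tree}, this graph is a
forest, so the tree embeds in it as an induced subgraph. It follows that
$\widetilde K$ embeds in $\HH^n$ as a connected union of walls.

Hence $\pi_1(K)$ is a subgroup of $\Gamma_0$, and $K$ embeds in
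$\HH^n/\pi_1(K)$. By Lemma~\ref{lem:tree} again, $\pi_1(K)$ is quasiconvex, and
therefore separable. By Scott's criterion \cite[Lem.~1.4]{Sc78}, the compact set
$K$ embeds in an intermediate finite cover.
\end{proof}

Let $D\subset M_1$ be the union of $X$ and all the $Y_{f,j}$. Let $\wD$ be its
preimage in $\HH^n$, and let $\DD$ be the set of facets contained in $\wD$. We
call the components of the preimage of $X$ the \emph{$X$-pages}, and define the
\emph{$Y_{f,j}$-pages} likewise. Each page is a connected union of facets in a
single wall, and has a boundary ridge over each boundary component of its image.

Since $K$ is embedded, two walls lying over $K$ can only cross over a seam.
Therefore, each ridge contained in $\wD$ is of one of the following two kinds.
\begin{enumerate}
\item[(I)] The ridge is interior to a page. Two opposite facets at the ridge
belong to this page, and the other two are not in $\DD$.
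\item[(II)] The ridge lies over a seam $A_{f,j}$. One red facet belongs to an
$X$-page, and the other is not in $\DD$. The blue facet on the negative side of
the red wall belongs to a $Y_{f,j-1}$-page, unless $j=1$, when it is not in
$\DD$. The blue facet on the positive side belongs to a $Y_{f,j}$-page, unless
$j=r$, when it is not in $\DD$.
\end{enumerate}

\subsection{The homomorphism \texorpdfstring{$\Phi$}{Phi}}
\label{subsec:phi}

Give each wall lying over $V_{f,j}$ the weight $w_{j+1}-w_j\in\Z^m$, and give
all other walls the weight $0$. Let $\eta$ be a $\Z^m$-valued function on the set
of regions which increases by the weight of a wall when that wall is crossed in
the positive direction. Since $\Gamma_1$ preserves weights and coorientations,
\[
\eta(g\Omega)=\Psi(g)+\eta(\Omega)
\]
for a homomorphism $\Psi\colon\Gamma_1\to\Z^m$. Clearly, $\Psi$ vanishes on the
stabilizers of regions, and hence on those of facets. Moreover, $\Psi$ factors
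through a free group, namely, the fundamental group of the graph dual to the
disjoint hypersurfaces $V_{f,j}\subset M_1$.

Apply Proposition~\ref{prop:relative} to $\Gamma_1$ and $\DD$, obtaining
$\phi\colon\Gamma_2\to\Z$. Let $e_1=(1,0,\dots,0)$, and put
\begin{equation}
\label{eq:Phi}
M'=\HH^n/\Gamma_2,\qquad \Phi=\Psi+\phi\, e_1\colon\Gamma_2\to\Z^m.
\end{equation}

\begin{lemma}
\label{lem:heights}
One can assign to each page $\Pi$ a vector $a(\Pi)\in\Z^m$ so that
$a(g\Pi)=\Phi(g)+a(\Pi)$ for all $g\in\Gamma_2$, and so that
\begin{equation}
\label{eq:offset}
a(\Pi)=a(\Pi')+w_j
\end{equation}
whenever an $X$-page $\Pi$ meets a $Y_{f,j-1}$- or $Y_{f,j}$-page $\Pi'$ along a
ridge over $A_{f,j}$. Furthermore, both $\Phi$ and $\Psi|_{\Gamma_2}$ have
finite cokernel.
\end{lemma}

\begin{proof}
The facets in $\DD$ lie in walls of weight $0$, so $\eta$ has a well-defined
value on each of them. An $X$-page is crossed only by blue walls. Hence $\eta$
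is constant on it, and we let $a_0$ be this constant. On a $Y_{f,j}$-page, $\eta$
changes only at the ridges over $C_{f,j}$. Thus, for some vector $a_0$, it equals
$a_0+w_j$ over the copy of $Q_2$ adjacent to $A_{f,j}$, and $a_0+w_{j+1}$ over
the copy adjacent to $A_{f,j+1}$. Both walls through a ridge of kind (II) have
weight $0$. Therefore $a_0$ satisfies \eqref{eq:offset}, and
$a_0(g\Pi)=\Psi(g)+a_0(\Pi)$ for all $g\in \Gamma_1$.

By Proposition~\ref{prop:relative}\eqref{r1}, there is an integer-valued
function $a_1$ on the set of components of $\wD$ which increases by $\phi(g)$
under each $g\in\Gamma_2$. The function $a=a_0+a_1e_1$ has the required
properties.

A $Y_{f,j}$-page meets an $X$-page $\Pi$ over $A_{f,j}$, and an $X$-page $g\Pi$
over $A_{f,j+1}$, where $g\in\Gamma_1$. By \eqref{eq:offset} for $a_0$, we have
$\Psi(g)=w_{j+1}-w_j$. Some positive power of $g$ lies in $\Gamma_2$. It preserves
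a component of $\wD$, so $\Phi$ and $\Psi$ agree on it. For
$f=2(1+t_1+\cdots+t_m)f_1$, the differences $w_{j+1}-w_j$ span $\Q^m$, and the
last claim follows.
\end{proof}

\section{The main result}
\label{sect:main}

We are now ready to prove Theorem~\ref{thm:main}, with $M'$ and $\Phi$ as in
\eqref{eq:Phi}. Part \eqref{m1} is proved in
\S\S\ref{subsec:reduce}--\ref{subsec:nonunit}, and part \eqref{m2} in
\S\ref{subsec:cv}.

\subsection{Reduction to the dual graph}
\label{subsec:reduce}

Let $\xi\in\R^m$ be nonzero, and put $\chi=\xi\cdot\Phi$.

First suppose that $\xi_1=0$, so that $m\ge2$ and $\chi=\xi\cdot\Psi$. The
homomorphism $\Psi|_{\Gamma_2}$ factors through an epimorphism onto a free group.
By Lemma~\ref{lem:heights}, this group has rank at least $m$. Thus
$\chi\notin\Sigma^1(M')$, by (S1).

Now suppose that $\xi_1\ne0$, and consider the action of $\Gamma_2$ on the dual
graph $\GG$ of \S\ref{subsec:walls}. On the stabilizers of regions and facets we
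have $\chi=\xi_1\phi$. By Proposition~\ref{prop:relative}, the hypothesis of
Lemma~\ref{lem:criterion} holds, and the dead edges are precisely the facets in
$\DD$. Define the height of a page $\Pi$, and of each of its facets, by
\[
h(\Pi)=\xi\cdot a(\Pi).
\]
By Lemma~\ref{lem:heights}, this is a height function. It remains to show that
$\GG_h$ is connected if and only if $\init_\xi f=\pm t^w$ for some $f$ on our
list. In the notation of \eqref{eq:terms}, the latter condition says that the
minimum of $\xi\cdot w_j$ is attained at a single index $j$.

\subsection{Some initial form is a unit}

Suppose that for some $f$ there are an index $p$ and a number $\epsilon>0$ such
that
\[
\xi\cdot w_j\ge\xi\cdot w_p+\epsilon\quad\text{for all $j\ne p$.}
\]
Say that a facet is \emph{joined} if its two regions lie in the same component
of $\GG_h$. All living facets are joined, and so are all dead facets of
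non-negative height. If three of the four facets at a ridge are joined, then so
is the fourth. Applying this to the ridges of kind (I), we see that the facets
of a page are either all joined or all not joined.

Assume that all $X$-pages of height at least $c$ are joined; this is true for
$c=0$. We claim that every $Y_{f,j}$-page $\Pi'$ with
$h(\Pi')\ge c-\epsilon-\xi\cdot w_p$ is joined.

For $j<p$, we argue by increasing induction on $j$. Choose a boundary ridge of
$\Pi'$ over $A_{f,j}$. By \eqref{eq:offset}, the $X$-page at this ridge has
height $h(\Pi')+\xi\cdot w_j\ge c$, so it is joined. The other red facet is
living. The other blue facet is either living, or belongs to a $Y_{f,j-1}$-page
of the same height as $\Pi'$, which is joined by induction. Hence $\Pi'$ is
joined. For $j\ge p$, we argue in the same way by decreasing induction, using a
boundary ridge over $A_{f,j+1}$. This proves the claim.

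Now let $\Pi$ be an $X$-page of height at least $c-\epsilon$, and choose a
boundary ridge over $A_{f,p}$. Each blue facet at this ridge is either living,
or belongs to a page of height $h(\Pi)-\xi\cdot w_p$. By the claim, both are
joined, and hence so is $\Pi$. We may therefore replace $c$ by $c-\epsilon$.
Iterating, we find that all $X$-pages are joined.

For any polynomial $f'$ on the list, increasing induction on $j$ now shows that
all $Y_{f',j}$-pages are joined. Thus every facet is joined, and $\GG_h$ is
connected.

\subsection{No initial form is a unit}
\label{subsec:nonunit}

Suppose instead that, for every $f$, the minimum of $\xi\cdot w_j$ is attained
at least twice. Fix a negative number $c$ which is smaller than all the numbers
$\xi\cdot w_j$, for all $f$. For $y\in\R$, put
\[
J_f(y)=\{i\mid y+\xi\cdot w_i\le c\}.
\]
By assumption, this set is empty or has at least two elements. Let $\EE$ be the
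set of facets that belong to one of the following pages:
\begin{itemize}
\item the $X$-pages of height at most $c$;
\item the $Y_{f,j}$-pages $\Pi'$ for which $J=J_f(h(\Pi'))$ is nonempty and
$\min J\le j<\max J$.
\end{itemize}
Since $\chi\ne0$, the set $\EE$ is nonempty. By the choice of $c$, its members
have negative height, and so they are not edges of $\GG_h$.

We claim that no ridge lies on exactly one facet of $\EE$. This is clear unless
the ridge is of kind (II). Suppose then that it lies over $A_{f,j}$. Let $\Pi$ be
the $X$-page containing it, and put $J=J_f(h(\Pi)-\xi\cdot w_j)$. The red facet
in $\Pi$ belongs to $\EE$ if and only if $j\in J$. By \eqref{eq:offset}, the same
set $J$ governs the two blue facets. If $J$ is empty, or $j<\min J$, or
$j>\max J$, then none of the four facets is in $\EE$. If $j=\min J$ or
$j=\max J$, then $\EE$ contains the red facet in $\Pi$ and one blue facet. In the
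remaining case, it contains both blue facets. This proves the claim.

Starting from one facet of $\EE$, select one more facet of $\EE$ at each of its
ridges, and continue in the same manner at the other ridges of each newly
selected facet. By Lemma~\ref{lem:tree}, the incidence graph of facets and
ridges is a forest, so no ridge is reached twice. We obtain a nonempty subset
$\EE'\subset\EE$ which contains either zero or two of the facets at each ridge.

By \S\ref{subsec:walls}, the indicator function of $\EE'$ is the coboundary of a
$\Z/2$-valued function on the set of regions. This function is not constant, yet
it is constant on each component of $\GG_h$. Therefore $\GG_h$ is disconnected.
This completes the proof of part \eqref{m1}.

\subsection{The characteristic variety}
\label{subsec:cv}

Let $z\in(\C^\times)^m$, and put $\rho=z^\Phi$. Suppose first that $z_1=1$. If
$m=1$, then $\rho$ is trivial, and it belongs to $\VV^1(M')$ because $b_1(M')>0$.
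If $m\ge2$, then $\rho=z^\Psi$ factors through an epimorphism onto a non-abelian
free group. Every character of such a group has nonzero first cohomology, and
inflation is injective in degree one. Hence $\rho\in\VV^1(M')$.

Now suppose that $z_1$ is not a root of unity, and that $f(z)=0$ for all $f$ on
the list. Define a $1$-cochain $\theta$ on $\GG$ by setting $\theta(E)=0$ for
$E\notin\DD$, and
\[
\theta(E)=
\begin{cases}
z^{a(\Pi)} & \text{if $E$ lies in an $X$-page $\Pi$},\\[2pt]
z^{a(\Pi)}\sum_{i\le j}\varepsilon_iz^{w_i}
& \text{if $E$ lies in a $Y_{f,j}$-page $\Pi$}.
\end{cases}
\]
The partial sum in the second line vanishes for $j=0$ and for $j=r$. Consider a
ridge over $A_{f,j}$, with $X$-page $\Pi$. By \eqref{eq:offset}, the value of
$\theta$ on the positive blue facet minus its value on the negative one is
$\varepsilon_jz^{a(\Pi)}$. The corresponding difference for the two red facets is
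the same, because the seam has sign $\varepsilon_j$. Thus $\theta$ sums to zero
around this ridge, and it clearly does so around the ridges not of kind (II).
Hence $\theta$ is the coboundary of a function $\beta$ on the set of regions.

Since $\theta(gE)=\rho(g)\theta(E)$, the number
$b(g)=\beta(g\Omega)-\rho(g)\beta(\Omega)$ does not depend on $\Omega$, and $b$
is a $1$-cocycle on $\Gamma_2$ with values in $\C_\rho$. Suppose $b$ is a
coboundary. After subtracting a constant from $\beta$, we have
$\beta(g\Omega)=\rho(g)\beta(\Omega)$ for all $g$ and $\Omega$. On the stabilizer
of a region, $\rho$ equals $z_1^\phi$, which is nontrivial. This forces
$\beta=0$, contradicting $\theta\ne0$. Therefore $\rho\in\VV^1(M')$, and the proof
of Theorem~\ref{thm:main} is complete. \qed

\section{Applications and examples}
\label{sect:apps}

Throughout this section, $M$ is a closed arithmetic hyperbolic manifold of
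simplest type, of dimension at least $4$.

\subsection{Polyhedral sets}
\label{subsec:polyhedral}

\begin{proof}[Proof of Theorem \ref{thm:intro-poly}]
Set $m=k+1$. Let $P$ be one of the polyhedra whose union is $U_\pm$. The open
cone in $\R^m$ on the set $\pm(\{1\}\times P)$ is defined by inequalities
$\xi\cdot w_1>0,\dots,\xi\cdot w_r>0$, for some distinct nonzero vectors
$w_j\in\Z^m$. Put
\[
f_P=1+2t^{w_1}+\cdots+2t^{w_r}.
\]
Then $\init_\xi f_P$ has the form $\pm t^w$ if and only if $\xi$ lies in this
cone. Apply Theorem~\ref{thm:main} to all the polynomials $f_P$, or to the
constant $2$ if there are none. Let $\alpha_0,\dots,\alpha_k$ be the coordinates
of $\Phi$. They are linearly independent, since $\Phi$ has finite cokernel, and
part \eqref{m1} of that theorem gives the desired equivalence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro-hnn}]
For \eqref{c1}, apply Theorem~\ref{thm:main} with $m=1$ and $f_1=1-2t$. Then
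$\Phi\in\Sigma^1(M')$ and $-\Phi\notin\Sigma^1(M')$, and the claim follows from
(S2).

For \eqref{c2}, apply Theorem~\ref{thm:intro-poly} with
$U_+=U_-=\R^2\setminus[0,1]^2$. The set $U_+$ is connected, so it is the
intersection of an affine plane with a single component of $\Sigma^1(M')$. It is
not convex, and its complement is not a finite union of affine subspaces.
\end{proof}

\begin{remark}
The base group of the HNN extension in Corollary~\ref{cor:intro-hnn}\eqref{c1} is
a finitely generated Kleinian group which is conjugate to a proper subgroup of
itself. Examples of this phenomenon are already known: a free group with this
property, inside a convex cocompact group, is constructed in \cite{PC26}.
\end{remark}

\subsection{Attaining the tropical bound}

Let $W=V(f_1,\dots,f_s)\subset(\C^\times)^m$. We say that $f_1,\dots,f_s$ form a
\emph{tropical basis} for $W$ if $\Trop(W)=\bigcap_i\Trop(V(f_i))$. This is
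automatic when $s=1$.

\begin{corollary}
\label{cor:sharp}
Let $f_1,\dots,f_s\in\Z[t_1^{\pm1},\dots,t_m^{\pm1}]$ be a tropical basis for $W$,
and suppose each $f_i$ has coefficients $\pm1$ at the vertices of its Newton
polytope. Let $M'$ and $\Phi$ be as in Theorem~\ref{thm:main}. Then, for every
$\xi\in\R^m$, the following are equivalent:
\begin{enumerate}
\item \label{s1} $\xi\cdot\Phi\notin\Sigma^1(M')$;
\item \label{s2} $\xi\in\Trop(W)$ or $\xi_1=0$;
\item \label{s3} $\xi\cdot\Phi\in\Trop(\VV^1(M'))$.
\end{enumerate}
\end{corollary}

\begin{proof}
By hypothesis, $\init_\xi f_i$ has the form $\pm t^w$ if and only if
$\xi\notin\Trop(V(f_i))$. Thus, \eqref{s1} and \eqref{s2} are equivalent by
Theorem~\ref{thm:main}\eqref{m1}. By Theorem~\ref{thm:suciu}, \eqref{s3} implies
\eqref{s1}.

To see that \eqref{s2} implies \eqref{s3}, let $W'$ be the union of the subtorus
$\{z_1=1\}$ and those components of $W$ on which $z_1$ is not a constant root of
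unity. On each of these components, the points where $z_1$ is not a root of
unity are Zariski dense. By Theorem~\ref{thm:main}\eqref{m2}, the map
$z\mapsto z^\Phi$ sends $W'$ into $\VV^1(M')$. Hence $\xi\mapsto\xi\cdot\Phi$ sends
$\Trop(W')$ into $\Trop(\VV^1(M'))$. The discarded components tropicalize into
the hyperplane $\xi_1=0$, so $\Trop(W')=\Trop(W)\cup\{\xi_1=0\}$.
\end{proof}

\begin{example}
Let $f=1+t_1+t_2$. Its tropical curve consists of the rays through $(1,0)$,
$(0,1)$, and $(-1,-1)$. Thus, $M$ has a finite cover $M'$ and a rational plane in
$H^1(M',\R)$ which meets both $\Trop(\VV^1(M'))$ and the complement of
$\Sigma^1(M')$ in exactly four rays: these three, and the ray through $(0,-1)$.
This set is not symmetric, so it cannot arise from a $3$-manifold or from a
K\"ahler manifold.
\end{example}

All the slices produced by our construction are polyhedral. We do not know
whether this is a limitation of the method.

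\begin{question}
Does every closed arithmetic hyperbolic manifold of dimension at least $4$ have
a finite cover whose BNS invariant is not polyhedral?
\end{question}

\end{document}
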